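\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\sCH}{{\mathcal{CH}}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\gr}{{\rm gr}}
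\newcommand{\can}{{\rm can}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\tors}{{\rm tors}}
\newcommand{\syn}{{\rm syn}}
\newcommand{\etl}{{\rm \acute{e}t}}
\newcommand{\kgl}{{\rm kgl}}
\newcommand{\KGL}{{\rm KGL}}
\newcommand{\MS}{{\rm MS}}
\newcommand{\RG}{R\Gamma}
\newcommand{\prism}{\boldsymbol{\Delta}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Torsion in the sheaf of 0-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We prove the Roitman torsion theorem as an isomorphism of group schemes.
Let $X$ be smooth and projective over a regular base, for instance a field,
and suppose that it has an Albanese scheme $A$. We show that the $n$-torsion
in the fppf sheaf of 0-cycles on $X$ is the finite flat group scheme $A[n]$
for every $n$, and that the Albanese kernel is a sheaf of $\Q$-vector spaces.
We also describe the torsion by syntomic cohomology. It follows that, in
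positive characteristic, the formal completion of this sheaf is always the
formal Albanese group. Over any field, the sheaf is representable exactly
when the Chow group of 0-cycles is finite-dimensional.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
Divisor classes on a smooth projective variety $X$ are the points of a group
scheme. This allows one to deform them and to specialize them, and it puts
a scheme structure on their $p$-torsion in characteristic $p$. A long-standing
aim in the study of algebraic cycles is to find out how much of this picture
survives for 0-cycles. Mumford \cite{Mumford} showed that $\CH_0(X)$ is in
general too large to be represented by a scheme. Bloch \cite{Bloch-Art} showed
that in characteristic zero its formal completion need not be a formal group.
Stienstra \cite{Stienstra} studied the formal completion in positive
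characteristic.

The torsion behaves better. Over an algebraically closed field,
Roitman \cite{Roitman}, Bloch \cite{Bloch-tor} and Milne \cite{Milne} proved
that it coincides with the torsion of the Albanese variety. This theorem has
since been extended to singular varieties (\cite{BiS}, \cite{KS}), to Suslin
homology (\cite{SS}, \cite{BVK}, \cite{Geisser}, \cite{GhK}) and to 0-cycles
with modulus (\cite{BK}, \cite{Krishna}). Krishna \cite{Krishna} also gave a
cohomological description of the prime-to-$p$ torsion with modulus, and deduced
that it is unchanged when the modulus is thickened.

All these results concern points with values in an algebraically closed field.
Such points do not see the connected part of the $p$-divisible group of the
Albanese variety $A$. For a supersingular abelian surface, the theorem of
Roitman and Milne at $p$ says that two groups are zero, whereas $A[p]$ has
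order $p^4$. We shall show that 0-cycles recover the whole group scheme $A[n]$,
and that they do so in families, in equal and in mixed characteristic.

\subsection{The main results}
Let $X \to S$ be a smooth projective morphism with geometrically connected
fibers of dimension $d \ge 1$. For an affine $S$-scheme $T$, let
\[
F_0(X/T) \subset K_0(X_T)
\]
be the subgroup generated by the classes $[\sO_x]$ of the sections
$x \in X(T)$. If $T$ is a geometric point, this is $\CH_0(X_T)$. We let
$\sCH_0(X/S)$ be the associated sheaf on the big fppf site of $S$. The idea of
defining a Chow functor by sheafifying $K$-theory in the fppf topology is due
to Benoist and Wittenberg \cite{BW}, who used it for 1-cycles on geometrically
rational threefolds.

An {\sl Albanese scheme} for $X/S$ is a projective abelian scheme $A/S$ with a
morphism $a: X \times_S X \to A$ such that $a(x,y) + a(y,z) = a(x,z)$ and
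such that $a(-,o)$ is an Albanese map on every geometric fiber. It exists if
$S$ is the spectrum of a field or if $\Pic^0_{X/S}$ is an abelian scheme
(see \cite{LS} for a general discussion). It gives an Abel-Jacobi map
$\rho: \sCH_0(X/S)_{\deg 0} \to A$.

\begin{thm}$($Roitman's torsion theorem$)$\label{thm:Intro-1}
Suppose that $X/S$ has an Albanese scheme $A$ and that one of the following
holds.
\begin{enumerate}
\item[(R)]
$S$ is regular.
\item[(H)]
$h^1(\sO_{X_s}) = h^0(\Omega^1_{X_s}) = \dim(A_s)$ at every geometric point $s$
of $S$ of positive characteristic.
\end{enumerate}
Then $\rho: \sCH_0(X/S)_{\deg 0} \to A$ is surjective and its kernel is a sheaf
of $\Q$-vector spaces. In particular, for every $n \ge 1$, the sheaf
$\sCH_0(X/S)[n]$ is represented by the finite flat group scheme $A[n]$.
\end{thm}

For a prime $l$, let $\sH^i(X/S, \Q_l/\Z_l(d))$ be the fppf sheaf associated to
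the syntomic cohomology $T \mapsto H^i_{\syn}(X_T, \Q_l/\Z_l(d))$ of Bhatt and
Lurie \cite{BL}. Where $l$ is invertible, syntomic cohomology is {\'e}tale
cohomology.

\begin{thm}$($Bloch's torsion theorem$)$\label{thm:Intro-2}
Under the hypotheses of Theorem~\ref{thm:Intro-1}, there is, for every prime
$l$, an isomorphism
\[
\sCH_0(X/S)\{l\} \simeq \sH^{2d-1}(X/S, \Q_l/\Z_l(d)).
\]
\end{thm}

These are statements on the big site, so they describe 0-cycles over all
$S$-algebras, reduced or not. In case (R) nothing is assumed about the fibers.
They may have a non-reduced Picard scheme or 1-forms which are not closed. As
far as we know, both theorems are new even for surfaces over a field of
characteristic $p$. The flat topology is essential: with the {\'e}tale
topology, Theorem~\ref{thm:Intro-1} fails for every variety in characteristic
$p$ which has a nonzero 2-form (Example~\ref{exm:etale}).

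For a family with no hypothesis at all, we show that the torsion is still
carried by a single curve. Call a morphism $Y \to Y'$ of smooth projective
varieties over an algebraically closed field $k$ {\sl 1-connected} if the
pull-back is injective on $H^1(\sO)$, on $H^0(\Omega^1)$ and on
$H^1_{\etl}(\Z/l)$ for all primes $l \neq {\rm char}(k)$. An example is the
inclusion of a smooth complete intersection curve of large degrees.

\begin{thm}\label{thm:Intro-3}
Let $S$ be arbitrary. Let $C \subset X$ be a closed smooth relative curve whose
geometric fibers are connected, and suppose that the inclusion is 1-connected
on all geometric fibers. Then
$(\Pic^0_{C/S})_{\tors} \to \sCH_0(X/S)_{\tors}$ is surjective.
\end{thm}

We do not know if (R) and (H) can both be dropped from
Theorem~\ref{thm:Intro-1}. We also do not treat singular fibers or a modulus.

\subsection{Applications}
The first application determines the infinitesimal structure of the sheaf of
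0-cycles away from characteristic zero.

\begin{cor}\label{cor:Intro-1}
Under the hypotheses of Theorem~\ref{thm:Intro-1}, let $T$ be an $S$-scheme
which is killed by a positive integer, and let $T_0 \subset T$ be defined by a
nilpotent ideal. Then $\rho$ induces an isomorphism
\[
\Ker\big(\sCH_0(X/S)(T) \to \sCH_0(X/S)(T_0)\big) \xrightarrow{\simeq}
\Ker\big(A(T) \to A(T_0)\big).
\]
\end{cor}

Thus, over a field of characteristic $p$, the formal completion of $\sCH_0$ is
the formal group of the Albanese variety for {\sl every} smooth projective
variety. In characteristic zero this is false as soon as $X$ has a nonzero
2-form. The second application says that Mumford's obstruction is the only
obstruction to representability.

\begin{cor}\label{cor:Intro-2}
Let $X$ be smooth, projective and geometrically connected over a field $k$.
Let $\Omega \supset k$ be algebraically closed and of infinite transcendence
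degree. The following are equivalent.
\begin{enumerate}
\item
$\sCH_0(X/k)$ is represented by a scheme.
\item
$\rho: \sCH_0(X/k)_{\deg 0} \to A$ is an isomorphism of fppf sheaves.
\item
The map $\CH_0(X_\Omega)_{\deg 0} \to A(\Omega)$ is injective.
\end{enumerate}
\end{cor}

Condition (3) holds for all rationally chain connected varieties, in any
characteristic. For complex surfaces with $p_g = 0$ it is Bloch's conjecture,
a proof of which is given in the recent preprint \cite{OAI}.

\subsection{Outline of proofs}
As in \cite{Bloch-tor}, \cite{Milne} and \cite{Krishna}, we express the torsion
through cohomology in degree $2d-1$ and then pass to hyperplane sections. We do
this over local rings on which every flat cover splits
(\S~\ref{sec:review}). These rings are far from regular. In
\S~\ref{sec:mot}, we therefore use the motivic cohomology of Elmanto-Morrow
and Bouis to translate the problem into syntomic cohomology.

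The main step is a vanishing theorem for the syntomic cohomology of prismatic
$F$-gauges of weights $0$, $1$ and $2$ (\S~\ref{sec:gauge}). It shows that the
second homology of $X$, which is responsible for Mumford's theorem, contributes
no torsion. In \S~\ref{sec:H1}, we use it to compare the first homology of $X$
with those of a curve and of $A$. The main results and their applications are
proved in \S~\ref{sec:RT}.

\subsection{Notations}
For an abelian group or sheaf $M$, we write $M[n]$, $M\{l\}$ and $M_{\tors}$ for
its $n$-torsion, its $l$-primary torsion and its torsion. A complex or spectrum
$M$ is $m$-connective if $\pi_i M = H^{-i}M = 0$ for $i < m$. Quotients, tensor
products and completions of complexes are derived. A functor of rings is
{\sl finitary} if it commutes with filtered colimits. Smooth projective schemes
over a base are assumed to have geometrically connected fibers.

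\section{Review of 0-cycles in families}\label{sec:review}
In this section, we construct the Abel-Jacobi map, introduce the rings on which
our assertions will be tested, and collect the facts about curves that we need.

\subsection{The Abel-Jacobi map}
The Euler characteristic gives a degree map on $F_0(X/T)$. Fix $o \in X(T)$,
write $a_o = a(-,o)$, and let $\mathcal{P}$ be the Poincar{\'e} bundle on
$A \times_S A^\vee$. The homomorphism
\[
K_0(X_T) \to \Pic_{A^\vee/S}(T), \qquad
\beta \mapsto \det R{\rm pr}_{2*}\big({\rm pr}_1^*\beta \otimes
(a_o \times 1)^*\mathcal{P}\big)
\]
sends $[\sO_x]$ to $a_o(x) \in A(T)$. Its restriction to $F_0(X/T)_{\deg 0}$ is
independent of $o$, and this defines $\rho$.

If $T$ is a geometric point, the kernel of $\CH_0(X_T) \to F_0(X/T)$ is torsion
by the Riemann-Roch theorem. It is killed by the Albanese map by the above, so
it vanishes by \cite{Roitman} and \cite{Milne}.

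\subsection{Test rings}\label{sec:test}
The following rings are points of the fppf topology (compare \cite{GK}).

\begin{defn}
Let $B$ be a complete Noetherian local ring. A {\sl test ring} over $B$ is a
filtered colimit $R$ of finite free local $B$-algebras such that every nonzero
finite free $R$-algebra admits an $R$-algebra map to $R$.
\end{defn}

Every $B$ has a test ring. To get one, take the tensor product of a set of
representatives of all nonzero finite free algebras, localize at a maximal
ideal, and repeat this countably many times.

A test ring $R$ is Henselian and has bounded $p$-power torsion for every prime
$p$. The residue fields at all its prime ideals are algebraically closed. Every
fppf cover of $\Spec(R)$ is refined by a finite free one, so it has a section.
Hence sheafification does not change the value of a presheaf at $R$.

\begin{lem}\label{lem:test}
Let $B_0$ be an excellent ring, let $\fp$ be a prime ideal and let $R$ be a test
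ring over the completion of $(B_0)_\fp$. Let $\Phi' \to \Phi$ be a map of
finitary functors from $B_0$-algebras to abelian groups. If an element of
$\Phi(B_0)$ lifts to $\Phi'$ over $R$, then it lifts over a flat finitely
presented $B_0$-algebra which has a prime ideal above $\fp$.
\end{lem}
\begin{proof}
The completion is a filtered colimit of smooth $B_0$-algebras by
\cite{Popescu-1}. So $R$ is a filtered colimit of flat finitely presented
$B_0$-algebras.
\end{proof}

The case $\Phi' = 0$ detects the vanishing of a section. So injectivity and
surjectivity of maps between the associated fppf sheaves can be checked on test
rings. {\sl From now until \S~\ref{sec:proofs}, $R$ is a test ring with residue
field $k$.}

\subsection{Curves}\label{sec:curves}
Let $C$ be a smooth projective curve over $R$. By Bertini's theorem on $C_k$,
every vector bundle on $C$ is filtered by line bundles, and every line bundle
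is defined by a $\Z$-linear combination of sections. These sections can be
chosen in any open set which meets $C_k$. Since
$\beta \cdot [\sO_x] = \rk(\beta)[\sO_x]$ for $\beta \in K_0(C)$, we get
\begin{equation}\label{eqn:curve}
F_0(C/R) = \Ker(\rk: K_0(C) \to \Z) \simeq \Pic(C).
\end{equation}

\begin{lem}\label{lem:Bertini}
Let $Y$ be smooth and projective over $R$, of positive relative dimension. Let
$\Sigma$ be a union of at most two disjoint sections and let $U \subset Y_k$ be
dense and open. There is a smooth projective $R$-curve $C \subset Y$,
containing $\Sigma$ and meeting $U$, such that $C_k \to Y_k$ is 1-connected and
$\Pic^0(Y_k) \to \Pic^0(C_k)$ is injective.
\end{lem}
\begin{proof}
Suppose that $\dim(Y_k) \ge 2$. A general hypersurface section $Z \subset Y_k$
of large degree through $\Sigma_k$ is smooth and connected \cite{AK} and meets
$U$. Its equation lifts to one which vanishes on $\Sigma$. The groups
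$H^0(\Omega^1_{Y_k}(-Z))$ and $H^0(\sO_Z(-Z))$ vanish. By Serre duality,
$H^1(L(-Z))$ vanishes for all $L$ in the bounded family $\Pic^0(Y_k)$. With the
weak Lefschetz theorem, this gives the required injectivity for
$Z \subset Y_k$. We conclude by induction on the dimension.
\end{proof}

We call such a $C$ a {\sl Lefschetz curve}.

\begin{lem}\label{lem:div}
Let $X$ be smooth and projective over $R$, of positive relative dimension,
with a section $o$.
\begin{enumerate}
\item
The group $F_0(X/R)_{\deg 0}$ is divisible.
\item
Let $a: (X,o) \to (A,0)$ be a map to an abelian scheme whose closed fiber is an
Albanese map. Let $C \subset X$ be a Lefschetz curve through $o$, with Jacobian
$J$. Then the induced map $q: J \to A$ is faithfully flat and its kernel $P$ is
an abelian scheme. The maps $J(R) \to A(R)$ and
$J(R)_{\tors} \to A(R)_{\tors}$ are surjective.
\end{enumerate}
\end{lem}
\begin{proof}
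The group of $R$-points of an abelian scheme is divisible. The group in (1) is
generated by differences of disjoint sections, and these come from Jacobians by
Lemma~\ref{lem:Bertini}. This proves (1).

On the closed fiber, the dual map $q^\vee: A^\vee \to J^\vee$ is the restriction
of line bundles. It is injective on points and on tangent vectors. So
$q^\vee$ is a closed immersion, and $P$ is the dual of the abelian scheme
$J^\vee/A^\vee$. The last assertions follow since fppf covers of $\Spec(R)$
split and $P(R)$ is divisible.
\end{proof}

\section{0-cycles and motivic homology}\label{sec:mot}
Our goal in this section is to lift 0-cycles to a covariant homology theory and
to compare it with syntomic cohomology.

\subsection{The motivic filtration}
We use the following results of Elmanto and Morrow \cite{EM} (over a field) and
Bouis \cite{Bouis-1}, \cite{Bouis-2} (in general).

\begin{thm}\label{thm:mot}
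For quasi-compact and quasi-separated schemes $Y$, the spectrum $K(Y)$ has a
multiplicative filtration $(\Fil^j K(Y))_{j \ge 0}$ by finitary Nisnevich
sheaves, with graded pieces $\Z(j)(Y)[2j]$, such that the following hold.
\begin{enumerate}
\item
The filtration splits rationally. If $Y$ has finite valuative dimension, the
connectivity of $\Fil^j K(Y)$ tends to infinity with $j$.
\item
$\Z(0)(Y) = \RG_{\rm cdh}(Y, \Z)$ and $H^1(Y, \Z(1)) = \sO(Y)^\times$.
\item
The projective bundle formula and the regular blow-up formula hold.
\item
For a prime $l$, there is a multiplicative map $\Z(*) \to \Z_l(*)^{\syn}$ which
respects first Chern classes. For a power $n$ of $l$, the cone of
$\Z/n(j) \to \Z/n(j)^{\syn}$ is the cdh sheafification of
$\tau^{>j}\Z/n(j)^{\syn}$.
\end{enumerate}
\end{thm}

\subsection{Homology}\label{sec:hom}
Let $\MS_R$ be the $\infty$-category of motivic spectra of Annala, Hoyois and
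Iwasa (\cite{AHI-1}, \cite{AHI-2}). It is the presentable stable symmetric
monoidal $\infty$-category obtained from the smooth $R$-schemes by imposing
Nisnevich descent and excision for smooth blow-ups, and by inverting $\P^1$.
Homotopy invariance is not imposed. By Theorem~\ref{thm:mot}(3), the sequences
$(\Fil^j K)_j$, $(K)_j$ and $(\Z(j)[2j])_j$ define oriented commutative rings
$\kgl$, $\KGL$ and $H\Z$ in $\MS_R$, with maps $\KGL \leftarrow \kgl \to H\Z$.

Let $Y$ be smooth and projective of relative dimension $r$ over $R$. By Atiyah
duality \cite{AHI-2}, the object $\Sigma^\infty Y_+$ is dualizable, and its dual
is the Thom spectrum of the negative of the tangent bundle. So cap product with
the fundamental class gives Poincar{\'e} duality for $Y$ with coefficients in
any $\kgl$-module. We set
\[
h(Y) = {\rm map}(\mathbf{1}, \Sigma^\infty Y_+ \otimes \kgl) \simeq \Fil^r K(Y).
\]
We write $h_i(Y)$, $h_i(Y, \Z/n)$ and $h_i(Y, \Q/\Z)$ for its homotopy groups
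with the indicated coefficients. They are covariant in $Y$. Each section $y$
has a class $[y] \in h_0(Y)$, and there is a surjective Bockstein map
\[
\partial: h_1(Y, \Q/\Z) \to h_0(Y)_{\tors}.
\]
Let $c: h_0(Y) \to \KGL_0(Y) \to K_0(Y)$ be the slant product with the class of
the diagonal in $K_0(Y \times_R Y)$. Then $c([y]) = [\sO_y]$.

\begin{lem}\label{lem:c}
The kernel of $c$ is torsion. If $Y$ is a curve, then $c$ maps $h_0(Y)$
isomorphically onto $F_0(Y/R) = \Pic(Y)$.
\end{lem}
\begin{proof}
For $\beta \in K_0(Y)$, the classes ${\rm pr}_1^*\beta$ and ${\rm pr}_2^*\beta$
have the same product with the diagonal. So the slant product
$\KGL_0(Y) \to K_0(Y)$ is $K_0(Y)$-linear. After Poincar{\'e} duality, it is
multiplication by some $\vartheta \in K_0(Y)$.

Let $\eta \in K_0(Y)$ be dual to the class of a section $y$. Since $R$ is
local, $\beta\eta = \rk(\beta)\eta$ for all $\beta$. Hence
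$[\sO_y] = \vartheta\eta = \rk(\vartheta)\eta$. Taking Euler characteristics, we
get $\rk(\vartheta) = \pm 1$. Classes of rank zero are nilpotent, so
$\vartheta$ is a unit. Thus $c$ is the natural map
$\pi_0 \Fil^r K(Y) \to K_0(Y)$ times a unit.

This map is rationally injective by Theorem~\ref{thm:mot}(1). For $r = 1$,
Theorem~\ref{thm:mot}(2) shows that it is injective and that its image is the
kernel of the rank. Now use \eqref{eqn:curve}.
\end{proof}

\subsection{Comparison with syntomic cohomology}
Let $\sC_r$ be the class of fields which have transcendence degree at most $r$
over an algebraically closed subfield. It is stable under algebraic extensions.
It also contains the residue field of any valuation on one of its members. The
next lemma is proved by an induction of the kind used in \cite[\S~2]{EHIK}.

\begin{lem}\label{lem:cdh}
Let $\sF$ be a finitary cdh sheaf of complexes in non-negative cohomological
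degrees. Suppose that $\sF$ vanishes on the Henselian valuation rings whose
residue field is in $\sC_r$. Let $Y \to Y_0$ be an integral morphism, where
$Y_0$ is Noetherian of finite dimension. If all residue fields of $Y$ are in
$\sC_r$, then $\sF(Y) = 0$.
\end{lem}
\begin{proof}
By Nisnevich descent and nil-invariance, $\sF$ vanishes on every ring whose
reduction is a valuation ring with fraction field in $\sC_r$. We extend $\sF$ to
pro-schemes by taking colimits. By Zariski descent on the inverse limit space,
$\sF$ vanishes on a pro-scheme if it vanishes on all its local rings.

We use induction on $\dim(Y_0)$. Let $U \subset Y$ be the inverse image of a
dense open subset of $Y_0$ and let $Z$ be the inverse image of its complement.
Then $\sF(Z) = 0$. Let $\sY_U$ be the pro-scheme of all finitely presented
proper $Y' \to Y$ which are isomorphisms over $U$. A local ring of
$\sY_U \times_Y Z$ is, up to nilpotents, a quotient of a valuation ring of a
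residue field of $U$ (see \cite[Chap.~0, \S~8.7]{FK}). So
$\sF(\sY_U \times_Y Z) = 0$, and descent for abstract blow-ups gives
$\sF(Y) \simeq \sF(\sY_U)$.

We now pass to the limit over $U$. Every element of the residue field at a
point of $\bigcap U$ extends to a map from some $\sY_U$ to $\P^1$. Every
idempotent on the zero-dimensional scheme $\bigcap U$ extends as well. So the
local rings of the limit are, up to nilpotents, valuation rings of residue
fields of $Y$. Hence $\sF$ vanishes on the limit, and $\sF(Y) = 0$.
\end{proof}

\begin{prop}\label{prop:syn}
Let $Y$ be smooth and projective of relative dimension $r$ over $R$. Let
$j \ge r$ and let $n$ be a power of a prime $l$. If $l$ is invertible in $k$,
then $\Z/n(j)(Y) \simeq \RG_{\etl}(Y_k, \mu_n^{\otimes j})$. Otherwise,
$\Z/n(j)(Y)$ is the syntomic complex of the $l$-adic formal scheme $\wh{Y}$.
\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:cdh} to the cone in Theorem~\ref{thm:mot}(4). The
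scheme $Y$ is defined over a finite $B$-algebra and its residue fields are in
$\sC_r$. By rigidity \cite[Theorem~5.2]{AMMN}, the complex
$\tau^{>j}\Z/n(j)^{\syn}$ has the same value on a Henselian local ring and on
its residue field $\kappa$. Let $\kappa \in \sC_r$.

If ${\rm char}(\kappa) \neq l$, this value is zero since $\kappa$ has
cohomological dimension at most $r$. If ${\rm char}(\kappa) = l$, we need
$H^1_{\etl}(\kappa, \Omega^j_{\log}) = 0$. We may assume that $\kappa$ is the
function field of a $j$-dimensional variety over an algebraically closed field.
The group is then the cokernel of $1 - {\rm C}$ on $\Omega^j_\kappa$, where
${\rm C}$ is the Cartier operator. It vanishes because every form lies in a
finite-dimensional ${\rm C}$-stable subspace.

So $\Z/n(j)(Y) \simeq \Z/n(j)^{\syn}(Y)$. If $l$ is invertible, we conclude by
proper base change. Otherwise, the fiber of the map to the syntomic complex of
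$\wh{Y}$ is the {\'e}tale cohomology of the extension by zero of
$\mu_n^{\otimes j}$ from $Y[1/l]$ (see \cite[\S~8.4]{BL}). This vanishes, again
by proper base change.
\end{proof}

\section{A vanishing theorem for $F$-gauges}\label{sec:gauge}
We assume in this section that ${\rm char}(k) = p > 0$. Bhatt and Scholze
\cite[Theorem~14.1]{BS} showed that the complexes $\Z_p(j)$ are discrete locally
in the quasi-syntomic topology. We need a statement of this kind with
coefficients and for the fppf topology, and we prove it in weights at most two.

\subsection{$F$-gauges over a test ring}\label{sec:F-gauge}
Let $\wh{R}$ be the $p$-adic completion of $R$, let
$R^\flat = \varprojlim_\varphi R/p$ and let $W = W(R^\flat)$. The Frobenius of
$R/p$ is surjective, so Fontaine's map $\theta: W \to \wh{R}$ is surjective. Let
$I = \Ker(\theta)$ and choose a distinguished element $\xi \in I$, for instance
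$p - [p^\flat]$. Then $(W, \xi)$ is a perfect prism. Put
$\wt{\xi} = \varphi(\xi)$.

For an $R$-scheme $Y$, let $\prism_Y$ be the Frobenius twist of the derived
prismatic cohomology of $\wh{Y}$ relative to $W$. Let $N^{\ge i}\prism_Y$ be its
Nygaard filtration, with $N^{\ge i}\prism_Y = \prism_Y$ for $i \le 0$ (see
\cite[\S~15]{BS} and \cite[\S~5.1]{BL}). We set
\[
\sN(Y) = \bigoplus_{i \in \Z} N^{\ge i}\prism_Y, \qquad \sN_R = \sN(\Spec(R)).
\]
This graded ring has an element $t$ of degree $-1$, which gives the transition
maps, and an element $u$ of degree $1$ with $tu = \xi$. There are two ring maps
$\can, \varphi: \sN(Y) \to \prism_Y$. The first forgets the filtration. The
second is the divided Frobenius $\varphi_i = \varphi/\wt{\xi}^{\,i}$ in degree
$i$. Thus
\[
\can(t) = 1, \quad \can(u) = \xi, \quad \varphi(t) = \wt{\xi}, \quad
\varphi(u) = 1.
\]
The map $\varphi_i$ identifies $N^{\ge i}/N^{\ge i+1}$ with the $i$-th step
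$\Fil_i$ of the conjugate filtration of $\prism_Y/\wt{\xi}$. This filtration is
exhaustive after $p$-completion, and $\gr_i$ is the cohomology of
$\wedge^i L_{\wh{Y}/(W/\xi)}[-i]$.

An {\sl $F$-gauge} over $R$ (see \cite{Bhatt}) is a graded $\sN_R$-module $M$ in
the derived sense, with $(p,\xi)$-complete terms, together with an equivalence
$M^\varphi \simeq M^{\can}$. Here $M^\varphi$ and $M^{\can}$ are the completed
base changes along $\varphi$ and $\can$. The $F$-gauges form a stable symmetric
monoidal $\infty$-category. The complex of maps from the unit to $M$ is
\[
\RG(M) = {\rm fib}(\varphi - \can: M_0 \to M^{\can}).
\]
The {\sl Hodge fiber} of $M$ is the graded complex $M \otimes_{\sN_R} k$. Its
part of {\sl weight} $w$ is its part in graded degree $-w$.

\subsection{The structure of $\sN_R$}
We write $D = \pi_0(\prism_R)/p$ and $N^i = \pi_0(N^{\ge i}\prism_R)/p$. Since
$N^{\ge 1}\prism_R$ is the fiber of $\prism_R \to \wh{R}$, there is a $W$-linear
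map $I \to N^1$. It sends $\xi$ to $u$. We do not distinguish $W$ and $I$ from
their images in $D$ and $N^1$.

\begin{lem}\label{lem:structure}
The ring $\sN_R$ is connective, and
\[
D = W + \can(N^2), \qquad D = \varphi_1(I) + \can(N^3), \qquad
W \subset \varphi_1(I).
\]
\end{lem}
\begin{proof}
We first treat a universal case. Let $W'$ be the $(p,\xi)$-completed perfection
of the free $\delta$-ring on $\xi$ and $f$, with $\delta(\xi)$ inverted. Let
$R' = W'/(\xi, f)$. The sequence $(p, \xi, f)$ is regular in $W'$. By
\cite[\S~7, \S~12]{BS}, the ring $\prism_{R'}$ is discrete, the sequence
$(\wt{\xi}, p)$ is regular in it, and
$N^{\ge i}\prism_{R'} = \varphi^{-1}(\wt{\xi}^{\,i}\prism_{R'})$. Moreover,
$\gr_i$ is free of rank one on $y^i/i!$, where $y = \varphi_1(f)$.

Suppose that $p = 2$. Put $b = \delta(f)/\delta(\xi) \in W'$ and $g = y - b$.
From $\varphi(f) = f^2 + 2\delta(f)$ and $\wt{\xi} = \xi^2 + 2\delta(\xi)$ we get
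$\wt{\xi}g = f^2 - b\xi^2$. Applying $\varphi$ gives
\[
\big(\wt{\xi}^{\,2} + 2\delta(\wt{\xi})\big)\varphi(g) =
\wt{\xi}^{\,2}\big(y^2 - \varphi(b)\big).
\]
Since $\delta(\wt{\xi})$ is a unit and $(\wt{\xi}, 2)$ is regular, it follows
that $g \in N^{\ge 2}\prism_{R'}$ and that
$2\delta(\wt{\xi})\varphi_2(g) \equiv y^2 - \varphi(b)$ modulo $\wt{\xi}$. So
$\varphi_2(g)$ generates $\gr_2$. Note that
\begin{equation}\label{eqn:g}
\can(g) = \varphi_1\big(f - \varphi^{-1}(b)\xi\big).
\end{equation}

We return to $R$. Let $\bar{I} = I/\xi W$. The complex $L_{\wh{R}/(W/\xi)}[-1]$
is connective. So each $\gr_i$ is connective, and $\pi_0(\gr_i)/p$ is the $i$-th
divided power of $\bar{I}/\bar{I}^2$ modulo $p$. In particular, $\prism_R$ is
connective. Each $f \in I$ gives a map $R' \to \wh{R}$, and the divided powers
are generated by products of elements coming from these maps. So
$\pi_0 N^{\ge i}\prism_R \to \pi_0\Fil_i$ is surjective modulo $p$, and hence
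surjective. By induction, all $N^{\ge i}\prism_R$ are connective.

The same description gives the following generators over $W$. The module
$D/\can(N^1)$ is generated by $1$, and $N^1/tN^2$ is generated by $I$. The
module $N^2/tN^3$ is generated by the products of two elements of $I$ and, if
$p = 2$, by the images of $g$. Finally, $\varphi_1(I)$ is a $W$-submodule of $D$
which contains $\varphi_1(u) = 1$. The lemma now follows from \eqref{eqn:g}.
\end{proof}

The ring $\pi_0\prism_R$ is a $\delta$-ring, so $\varphi$ is the $p$-th power map
on $D$. The ring $D$ is derived $\xi$-complete, so the pair $(D, \xi D)$ is
Henselian. The $p$-th power of an element of $\can(N^1)$ is divisible by
$\wt{\xi} = \xi^p$. It follows that $\pi_0\sN_R$ is a graded local ring with
residue field $k$.

Let $M$ be a dualizable $F$-gauge. Then $M/(p,\xi)$ is a perfect graded module
over $\sN_R/(p,\xi)$, so Nakayama's lemma applies. If the Hodge fiber of $M$ is
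$m$-connective, then so is $M$, and $\pi_m M$ is generated by any homogeneous
lifts of a basis of $\pi_m$ of the Hodge fiber. In particular, $\RG(M)$ is then
$(m-1)$-connective.

\subsection{The vanishing theorem}
We can improve this bound by one in small weights.

\begin{thm}\label{thm:van}
Let $M$ be a dualizable $F$-gauge over $R$. Suppose that its Hodge fiber is
$m$-connective and that $\pi_m$ of the Hodge fiber has weights in $\{0,1,2\}$.
Then $\RG(M)$ is $m$-connective.
\end{thm}
\begin{proof}
Choose generators $e_1, \cdots, e_s$ of $\pi_m M$, where $e_i$ has degree $-w_i$
and $0 \le w_i \le 2$. Let $Q = \pi_m(M^{\can})/p$. This $D$-module is generated
by the $\can(e_i)$, and also by the $\varphi(e_i)$. Write
\[
\varphi(e_i) = \sum_j b_{ij}\,\can(e_j), \qquad
\can(e_i) = \sum_j c_{ij}\,\varphi(e_j)
\]
with coefficients in $D$. Let $E \subset Q$ be the image of
$\varphi - \can: \pi_m(M_0)/p \to Q$. It is only an additive subgroup. Since
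$\RG(M)$ is $p$-complete, it suffices to prove that $E = Q$. We consider the
ideal
\[
\fv = \{x \in D \ | \ xQ \subset E\}.
\]

{\sl Step 1. If $n \in N^2$ and $\varphi_2(n) \in \fv$, then $\can(n) \in \fv$.}
For $x \in D$, the element $z = x\,t^{2-w_i}n\,e_i$ has degree zero, and
$\varphi(z) \in \varphi_2(n)Q \subset E$. Hence
$x\,\can(n)\can(e_i) = \can(z)$ lies in $E$.

{\sl Step 2. We have $\xi^5 \in \fv$ and $\can(N^5) \subset \fv$.}
For $x_i \in D$, put $z = \sum_i x_i\,\xi^{5-w_i}u^{w_i}e_i$. Then
\[
(\can - \varphi)(z) = \xi^5 \sum_j
\Big(x_j - \sum_i \xi^{p(5-w_i)-5}\,b_{ij}\,x_i^p\Big)\can(e_j).
\]
The exponents $p(5-w_i)-5$ are positive. So the equations which prescribe the
values of the brackets are {\'e}tale over $D$ and are solvable modulo $\xi$.
They are solvable in $D$ by Hensel's lemma. This shows that $\xi^5 \in \fv$. For
$n \in N^5$, we then have $\varphi_2(t^3n) = \xi^{3p}\varphi_5(n) \in \fv$, and
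Step~1 gives $\can(n) \in \fv$.

{\sl Step 3. We have $\can(N^3) \subset W + \fv$.}
Let $n \in N^3$. By Lemma~\ref{lem:structure}, we can write
$\varphi_3(n) = \varphi_1(f) + \can(n')$ with $f \in I$ and $n' \in N^3$. Then
\[
\varphi_2(tn - \xi u f) = \xi^p\can(n') = \can(u^pn') \in \can(N^5) \subset \fv.
\]
By Step~1, we get $\can(n) - \xi^2f \in \fv$.

{\sl Step 4. We have $D = W + \fv$.}
Step~3 and Lemma~\ref{lem:structure} give $D = \varphi_1(I) + \fv$. So for
$n \in N^2$, there is $f \in I$ with $\varphi_2(n - uf) \in \fv$. By Step~1, we
have $\can(n) - \xi f \in \fv$. Now use $D = W + \can(N^2)$.

{\sl Step 5. The conclusion.}
By Steps~4 and 2, the ring $D/\fv$ is a quotient of $R^\flat/I^5R^\flat$. Since
$p^3 \ge 5$, it is a quotient of
\[
R^\flat/\varphi^3(I)R^\flat \simeq R^\flat/IR^\flat = R/p.
\]
So there is a surjective ring map $R \to D/\fv$. Given $y_j \in D$, consider the
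equations
\[
x_j^p - \sum_i \xi^{w_i}c_{ij}\,x_i = y_j \qquad (1 \le j \le s)
\]
over $D/\fv$. Any lift of these equations to $R$ defines a free $R$-algebra of
rank $p^s$. Since $R$ is a test ring, they have a solution in $D/\fv$. We lift
it to $D$ and put $z = \sum_i x_iu^{w_i}e_i$. Then
$(\varphi - \can)(z) \equiv \sum_j y_j\varphi(e_j)$ modulo $\fv Q$. Hence
$Q = E + \fv Q = E$.
\end{proof}

\section{The first homology with torsion coefficients}\label{sec:H1}
In this section, we show that $h_1(-, \Q/\Z)$ turns 1-connected maps into
surjections and the Albanese map into an injection.

\subsection{Realizations}
Suppose first that ${\rm char}(k) = p > 0$. For a smooth $R$-scheme $Y$ of
finite presentation, both $\sN(Y)^{\can}$ and $\sN(Y)^\varphi$ are equivalent to
$\prism_Y$. So $\sN(Y)$ is an $F$-gauge. The functor $\sN$ satisfies {\'e}tale
descent, the K{\"u}nneth formula, the projective bundle formula and the blow-up
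formula (see \cite[\S~5, \S~9]{BL}, and also \cite[\S~4]{Kipp}).

The reduced part of $\sN(\P^1)$ is the invertible object
$\mathbf{1}\{-1\}[-2]$, where the Breuil-Kisin twist $\mathbf{1}\{1\}$ has
weight one. The complex $\RG(\sN(Y)\{j\})$ is the syntomic complex
$\Z_p(j)(\wh{Y})$. By the universal property of $\MS_R$, the functor $\sN$
extends to a contravariant exact symmetric monoidal functor on the compact
objects of $\MS_R$.

Let $Y$ be smooth and projective. By Atiyah duality, $\sN(Y)$ is dualizable.
Let $G(Y)$ be its dual, which is covariant in $Y$. By the Hodge-Tate comparison,
$\pi_i$ of the Hodge fiber of $G(Y)$ is the Hodge homology
\[
H_i(Y_k) = \bigoplus_{0 \le w \le i} H^{i-w}(Y_k, \Omega^w)^\vee,
\]
where the $w$-th summand has weight $w$.

\begin{prop}\label{prop:real}
Let $Y$ be smooth and projective of relative dimension $r$ over $R$, and let
$n$ be a power of a prime $l$. Then
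$h_1(Y, \Z/n) \simeq H^{2r-1}(Y, \Z/n(r))$. This group is identified, covariantly
in $Y$ and compatibly in $n$, with
\begin{enumerate}
\item
$H_1^{\etl}(Y_k, \Z/n)$ if $l \neq {\rm char}(k)$;
\item
$\pi_1(\RG(G(Y))/n)$ if $l = {\rm char}(k)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $l = p = {\rm char}(k)$. The functor $\RG \circ \sN$ on compact objects is
represented by the ring spectrum $(\Z_p(j)(\wh{\ })[2j])_j$ in $\MS_R$. It
receives a map from $H\Z$ by Theorem~\ref{thm:mot}(4). The homology of $Y$ with
coefficients in this spectrum is its value on the dual of $\Sigma^\infty Y_+$,
which is $\RG(G(Y))$. So we have a natural map $h(Y) \to \RG(G(Y))$.
Poincar{\'e} duality and Proposition~\ref{prop:syn} give
\[
\Z/n(r+j)(Y)[2r+2j] \simeq \RG(G(Y)\{j\})[2j]/n \qquad (j \ge 0).
\]
The left side is the graded piece of $K(Y)/n$ of index $r+j$. The right side is
$(2j-1)$-connective. For $j = 1$ it is even 2-connective, by
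Theorem~\ref{thm:van}. Since $Y$ has finite valuative dimension, it follows that
$\Fil^{r+1}K(Y)/n$ is 2-connective. The case $j = 0$ now gives the result.

If $l \neq {\rm char}(k)$, the same argument applies with $\RG_{\etl}(Y_k, \Z_l)$
in place of $\sN(Y)$. The graded piece of index $r+j$ is then $2j$-connective
because $Y_k$ has cohomological dimension $2r$.
\end{proof}

\begin{cor}\label{cor:curve}
We have $h_1(\Spec(R), \Q/\Z) = 0$. For a smooth projective curve $C$ over $R$,
the map $c\partial: h_1(C, \Q/\Z) \to \Pic(C)_{\tors}$ is an isomorphism.
\end{cor}
\begin{proof}
The first assertion is the case $r = 0$ of Proposition~\ref{prop:real}. By
Lemma~\ref{lem:c}, only the injectivity remains in the second. The kernel of the
Bockstein map on $h_1(C, \Z/n) = H^1(C, \Z/n(1))$ is contained in the image of
$H^1(C, \Z(1))/n = R^\times/n = 0$.
\end{proof}

\subsection{A weak Lefschetz theorem}

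\begin{prop}\label{prop:Lef}
Let $Y \to Y'$ be a morphism of smooth projective $R$-schemes whose closed fiber
is 1-connected. Then $h_1(Y, \Q/\Z) \to h_1(Y', \Q/\Z)$ is surjective.
\end{prop}
\begin{proof}
For primes different from ${\rm char}(k)$, this follows from
Proposition~\ref{prop:real}(1). Let $p = {\rm char}(k) > 0$ and let $M$ be the
cone of $G(Y) \to G(Y')$. The map $H_1(Y_k) \to H_1(Y'_k)$ is surjective, so the
Hodge fiber of $M$ is 2-connective. Its $\pi_2$ is built from a quotient of
$H_2(Y'_k)$ and a subspace of $H_1(Y_k)$, so it has weights in $\{0,1,2\}$. By
Theorem~\ref{thm:van}, we have $\pi_1(\RG(M)/p^\nu) = 0$ for all $\nu$. Now apply
Proposition~\ref{prop:real}(2).
\end{proof}

\subsection{Comparison with the Albanese scheme}\label{sec:Alb}

\begin{defn}\label{defn:adm}
Let $a: (X, o) \to (A, 0)$ be a map from a smooth projective $R$-scheme of
relative dimension $d \ge 1$ to a projective abelian scheme. We call it
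{\sl admissible} if its closed fiber is an Albanese map and if, when
${\rm char}(k) = p > 0$, one of the following holds.
\begin{enumerate}
\item[(R)]
The data $(X, o, A, a)$ come by base change along a local map $O \to R$, where
$O$ is a complete regular local ring whose residue field is finitely generated
over $\mathbb{F}_p$.
\item[(H)]
$h^1(\sO_{X_k}) = h^0(\Omega^1_{X_k}) = \dim(A_k)$.
\end{enumerate}
\end{defn}

Let $a$ be admissible and let ${\rm char}(k) = p > 0$. Write $g = \dim(A_k)$. For
a pointed $Y$, we have $G(Y) = \mathbf{1} \oplus \wt{G}(Y)$. The addition on $A$
gives a Pontryagin product on $\wt{G}(A)$. We define
\[
G_1(A) = {\rm Cone}\big(\wt{G}(A) \otimes \wt{G}(A) \to \wt{G}(A)\big), \qquad
F = {\rm fib}\big(\wt{G}(X) \to \wt{G}(A) \to G_1(A)\big).
\]

\begin{lem}\label{lem:F}
The Hodge fiber of $F$ is 1-connective. Its $\pi_1$ is the kernel of
$H_1(X_k) \to H_1(A_k)$, and its $\pi_2$ has weights in $\{0,1,2\}$.
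\end{lem}
\begin{proof}
The Pontryagin algebra $H_*(A_k)$ is the exterior algebra on $H_1(A_k)$. So the
Hodge fiber of $G_1(A)$ is 1-connective, with $\pi_1 = H_1(A_k)$, $\pi_2 = 0$ and
$\pi_3 \subset H_1(A_k)^{\otimes 2}$.

It remains to see that $H_1(X_k) \to H_1(A_k)$ is surjective. The pull-back is
injective on $H^1(\sO)$ because $A_k^\vee$ is a subscheme of $\Pic_{X_k}$. It is
injective on $H^0(\Omega^1)$ by Igusa's theorem \cite{Igusa}.
\end{proof}

\begin{lem}\label{lem:reg}
There is a fiber sequence $F' \to F \to F''$ of dualizable $F$-gauges such that
$F'$ satisfies the hypotheses of Theorem~\ref{thm:van} with $m = 2$, and a power
of $p$ acts as zero on $F''$.
\end{lem}
\begin{proof}
In case (H), we take $F' = F$ by Lemma~\ref{lem:F}. Assume that we are in case
(R).

{\sl Descent to a Noetherian prism.}
Let $\Lambda$ be a Cohen ring of the residue field $\kappa$ of $O$. We can write
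$O = \fS/(\xi)$, where $\fS = \Lambda[[x_1, \cdots, x_s]]$ and $\xi \equiv p$
modulo $(x_1, \cdots, x_s)$. Choose a Frobenius lift on $\Lambda$ and put
$\varphi(x_i) = x_i^p$. Then $(\fS, \xi)$ is a prism and $\varphi$ is finite and
free. Since $R$ is a test ring, the map $O \to R$ extends to
$(\varinjlim_\varphi \fS)/\xi$. So it lifts to a $\delta$-map $\fS \to W$. We take
the image of $\xi$ as the distinguished element in \S~\ref{sec:F-gauge}.

Let $\sN_\fS = \fS[u,t]/(ut - \xi)$. This is a regular graded local ring. For
$Y$ smooth and projective over $O$, the Nygaard filtration relative to $\fS$
gives a perfect graded $\sN_\fS$-module $M$. Here $M[1/u]_0$ is the prismatic
cohomology of $Y$ over $\fS$, and $M \otimes_{\sN_\fS} O$ is the Hodge cohomology
of $Y/O$. There is an equivalence
\begin{equation}\label{eqn:BK}
\varphi^*(M[1/u]_0) \simeq M[1/t]_0.
\end{equation}
Any perfect graded module with an equivalence \eqref{eqn:BK} gives a dualizable
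$F$-gauge over $R$ by base change. For the above $M$, this is $\sN(Y_R)$.

So $F$ is the base change of an object $F_\fS$ which is defined by the same
formulas. Localization and $\varphi^*$ are exact and $\sN_\fS$ is regular.
Hence the truncations of $F_\fS$ are again perfect and inherit \eqref{eqn:BK}.
We let $F'$ and $F''$ be the base changes of $\tau_{\ge 2}F_\fS$ and $H[1]$, where
$H = \pi_1F_\fS$.

{\sl The weights of $F'$.}
By Lemma~\ref{lem:F}, the minimal graded free model
$\cdots \to L_2 \to L_1$ of $F_\fS$ has $L_1$ and $L_2$ generated in degrees
$-2, -1, 0$. On both modules, $t$ is bijective from degree $i$ to degree $i-1$
for $i \le -2$, and $u$ is bijective from degree $i$ to degree $i+1$ for
$i \ge 0$. The same then holds for $\Ker(L_2 \to L_1)$. So this kernel and its
quotient $\pi_2F_\fS$ are generated in degrees $-2, -1, 0$. This is the
assertion about $F'$.

{\sl The module $H$ is killed by a power of $p$.}
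This will finish the proof. The module $H$ is finitely generated, and its
formation commutes with base change. We have to show that its support has no
point of characteristic zero.

The map $a$ induces an isomorphism on $H^1_{\etl}(\Q_l)$ over the closed point
of $\Spec(O)$, and hence over every point. So it induces an isomorphism on the
first Hodge homology at every point of characteristic zero. The computation of
Lemma~\ref{lem:F} shows that $H/(u,t)H$ vanishes at these points. The support of
$H$ is closed and homogeneous. It therefore has no point of characteristic zero
on $\{ut = 0\} = \{\xi = 0\}$.

It remains to show that $H'[1/p] = 0$, where $H' = H[1/u]_0$. We use Dwork's
trick of iterating the Frobenius. Let $\alpha: \fS \to K$ be a map to a field of
characteristic zero. If $H' \otimes_\alpha K \neq 0$, then $\alpha(\xi) \neq 0$ by
what we have just shown. Since $H'[1/\xi] \simeq (\varphi^*H')[1/\xi]$ by
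\eqref{eqn:BK}, it follows that $H' \otimes_{\alpha\varphi} K \neq 0$. So
$\Ker(\alpha\varphi^\nu)$ is in the support of $H'$ for all $\nu \ge 0$.

On the other hand, the prime $(x_1, \cdots, x_s)$ is not in this support. Indeed,
the minimal model of $G_1(A)$ has rank $2g$ in homological degree one and
vanishes in degree two. By the crystalline comparison, the fiber of $H'$ at this
prime is therefore, up to a Frobenius twist, the kernel of a surjection from
$H^1_{\rm crys}(X_\kappa/\Lambda)[1/p]^\vee$ onto a vector space of dimension
$2g$. The source also has dimension $2g$ by \cite[II.3.11]{Illusie}. So $H'$ is
killed by some $b \in \fS$ with constant term $b_0 \neq 0$.

If $H'[1/p] \neq 0$, we can choose $\alpha$ to be a closed point of
$\Spec(\fS[1/p])$. Then $K$ is finite over $\Lambda[1/p]$ and
$|\alpha(x_i)| < 1$. For large $\nu$ we get
$|\alpha\varphi^\nu(b)| = |b_0| \neq 0$. This is a contradiction.
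\end{proof}

\begin{prop}\label{prop:inj}
If $a$ is admissible, then $a_*: h_1(X, \Q/\Z) \to h_1(A, \Q/\Z)$ is injective.
\end{prop}
\begin{proof}
For $l \neq {\rm char}(k)$, the map
$H_1^{\etl}(X_k, \Z_l) \to H_1^{\etl}(A_k, \Z_l)$ is surjective with finite
kernel. So it becomes an isomorphism after tensoring with $\Q_l/\Z_l$, and we
apply Proposition~\ref{prop:real}(1).

Let $p = {\rm char}(k) > 0$. By Proposition~\ref{prop:real}(2) and
Corollary~\ref{cor:curve}, a $p$-primary class in the kernel comes from
$\pi_1(\RG(F) \otimes \Q_p/\Z_p)$. By Lemma~\ref{lem:reg}, this group equals
$\pi_1(\RG(F') \otimes \Q_p/\Z_p)$. It is zero by Theorem~\ref{thm:van}.
\end{proof}

\section{Roitman's torsion theorem for the sheaf of 0-cycles}\label{sec:RT}
We now prove the results of \S~\ref{sec:Intro}, beginning with the case of a
test ring.

\subsection{The main result over a test ring}

\begin{lem}\label{lem:tors}
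Let $i: C \to X$ be a map from a smooth projective curve to a smooth projective
scheme over $R$, whose closed fiber is 1-connected. Then
\[
F_0(X/R)_{\tors} = c\partial\big(h_1(X, \Q/\Z)\big) =
i_*\big(\Pic(C)_{\tors}\big).
\]
\end{lem}
\begin{proof}
If $\sum n_j[\sO_{x_j}]$ is torsion, then $\sum n_j[x_j] \in h_0(X)$ is torsion by
Lemma~\ref{lem:c}. So the first group is contained in the second. The group
$h_0(C)$ is generated by sections, so $c$ commutes with $i_*$. By
Proposition~\ref{prop:Lef}, the second group is contained in the third. The
third is contained in the first by \eqref{eqn:curve}.
\end{proof}

\begin{thm}\label{thm:main}
Let $a: X \to A$ be admissible. Then both maps
\[
h_1(X, \Q/\Z) \xrightarrow{c\partial} F_0(X/R)_{\tors} \xrightarrow{\rho}
A(R)_{\tors}
\]
are isomorphisms. The map $\rho: F_0(X/R)_{\deg 0} \to A(R)$ is surjective and
its kernel is uniquely divisible.
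\end{thm}
\begin{proof}
Choose a Lefschetz curve $i: C \to X$ through $o$. Let $j: (C, o) \to (J, 0)$ be
the map to its Jacobian. By Lemma~\ref{lem:div}, there is an exact sequence of
abelian schemes
\[
0 \to P \to J \xrightarrow{q} A \to 0, \qquad qj = ai.
\]
The two maps in the theorem are surjective by Lemmas~\ref{lem:tors} and
\ref{lem:div}. So it suffices to show that their composite is injective.

Let $\alpha$ be in its kernel. By Proposition~\ref{prop:Lef}, we have
$\alpha = i_*\beta$ for some $\beta \in h_1(C, \Q/\Z)$. The point
$z = c\partial\beta \in J(R)_{\tors}$ satisfies $q(z) = 0$, so it lies in
$P(R)_{\tors}$. If $P = 0$, then $\beta = 0$ by Corollary~\ref{cor:curve} and we
are done.

Otherwise, let $C' \subset P$ be a Lefschetz curve through $0$ and let
$i': C' \to J$ be the inclusion. We apply Lemma~\ref{lem:div} to the identity
map of $P$. With Corollary~\ref{cor:curve}, it gives a class
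$\beta' \in h_1(C', \Q/\Z)$ such that the 0-cycle $c\partial\beta'$ has sum $z$ in
$P(R)$.

The map $j$ is 1-connected on the closed fiber. So $i'_*\beta' = j_*\beta''$ for
some $\beta'' \in h_1(C, \Q/\Z)$, by Proposition~\ref{prop:Lef}. We apply
$c\partial$ and then the Abel-Jacobi map of $J$ to this equality, and find that
$c\partial\beta'' = z$. By Corollary~\ref{cor:curve}, we must have
$\beta'' = \beta$. Therefore
\[
a_*\alpha = q_*j_*\beta = (qi')_*\beta' = 0,
\]
because $qi'$ factors through $\Spec(R)$. Proposition~\ref{prop:inj} now gives
$\alpha = 0$.

Finally, $\rho$ is a surjection of divisible groups by Lemma~\ref{lem:div}. As
it is bijective on torsion, its kernel is uniquely divisible.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:Intro-1}, \ref{thm:Intro-2} and
\ref{thm:Intro-3}}\label{sec:proofs}
All presheaves which occur in these theorems are finitary. Each assertion says
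that a given section over an affine $S$-scheme $T$ vanishes, or lifts, over a
flat finitely presented $T$-scheme whose image contains a given point $\tau$.

After shrinking $T$, we can descend the section and all the schemes and maps
involved to a finitely generated ring $B_0$. Let $\fp$ be the image of $\tau$.
The hypotheses on geometric fibers hold at $\fp$. By Lemma~\ref{lem:test}, it
suffices to prove the assertion over a test ring $R$ over the completion of
$(B_0)_\fp$. So Theorem~\ref{thm:Intro-3} follows from Lemma~\ref{lem:tors}.

For the other two theorems, we check that $a(-, o): X_R \to A_R$ is admissible
for some $o \in X(R)$. This is clear in case (H). In case (R), the local ring of
$S$ below $\tau$ is a filtered colimit of regular local rings which are
essentially of finite type over $\Z$ (see \cite{Popescu-2}). So we can choose
$B_0$ such that $(X, A, a)$ comes from one of these rings by a local map to
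$(B_0)_\fp$. We complete this ring and pass to a finite {\'e}tale local
extension $O$ over which $X$ has a section. Then $O$ maps to $R$, as
Definition~\ref{defn:adm} requires.

Theorem~\ref{thm:Intro-1} now follows from Theorem~\ref{thm:main}. For
Theorem~\ref{thm:Intro-2}, we consider the natural maps of presheaves
\[
H^{2d-1}_{\syn}(X_T, \Q_l/\Z_l(d)) \longleftarrow
\pi_1\big(\Fil^dK(X_T); \Q_l/\Z_l\big) \longrightarrow K_0(X_T),
\]
where the second is given by the Bockstein map. Over $R$, the first map is an
isomorphism by Propositions~\ref{prop:syn} and \ref{prop:real}. The second
differs from $c\partial$ by the unit $\vartheta$ of Lemma~\ref{lem:c}, which acts
on $F_0(X/R)$ by a sign. So it is injective with image $F_0(X/R)\{l\}$, by
Theorem~\ref{thm:main}. This gives the required isomorphism of sheaves.
\qed

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:Intro-1}]
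The map $\rho$ is an isomorphism on torsion subsheaves. So it suffices to show
that the sections in both kernels are locally torsion. For $A$, this is
standard.

Let $z$ be in the kernel for $\sCH_0$. Working locally and passing to a limit, we
may assume that $T$ is Henselian local and that $z \in F_0(X/T)$. The
restriction of $z$ to $T_0$ vanishes after a finite free base change. So it is
torsion in $K_0(X_{T_0})$, by the transfer. The kernel of
$K_0(X_T) \to K_0(X_{T_0})$ is torsion by \cite{Weibel} and Zariski descent.
Hence $z$ is torsion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Intro-2}]
Condition (2) implies (3). It also implies (1), since the sheaf is then a
disjoint union of $A$-torsors. To prove (2), we may assume that $k$ is
algebraically closed. Fix $o \in X(k)$.

Assume (1). The representing group scheme is locally of finite type, since the
sheaf is finitary. The morphism $x \mapsto [\sO_x] - [\sO_o]$ from the projective
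variety $X$ then factors through a homomorphism $A \to \sCH_0(X/k)_{\deg 0}$.
This is a section of $\rho$, and it is surjective because $X$ generates the
sheaf. So (2) holds.

Assume (3). We use the decomposition of the diagonal of Bloch and Srinivas
\cite{BlS}. Choose a Lefschetz curve $i: C \to X$ through $o$ and a homomorphism
$\sigma: A \to J$ such that $q\sigma$ is multiplication by some $m \ge 1$. There
is a class $\Gamma \in K_0(X \times X)$ whose value at $x \in X(R)$, for any test
ring $R$ over $k$, is
\[
\Gamma_x = m([\sO_x] - [\sO_o]) - i_*\sigma(a(x,o)) \in \Ker(\rho).
\]
By (3), the class $\Gamma$ vanishes over the algebraic closure of $k(X)$. So a
nonzero multiple of it vanishes over a dense open subset $U \subset X$.

The group $F_0(X/R)$ is generated by the sections in $U(R)$, as one sees by
moving a section along a curve as in \S~\ref{sec:curves}. So any
$z \in \Ker(\rho)$ can be written as $\sum n_j[\sO_{x_j}]$ with $x_j \in U(R)$.
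Then $mz = \sum n_j\Gamma_{x_j}$ is torsion. Theorem~\ref{thm:Intro-1} gives
$z = 0$, and Lemma~\ref{lem:test} gives (2).
\end{proof}

We end with the example promised in \S~\ref{sec:Intro}. It uses the invariant
of Mumford \cite{Mumford}.

\begin{exm}\label{exm:etale}
Let $k$ be algebraically closed and let $\omega$ be a 2-form on $X$. Suppose
that $\omega(v,w) = 1$ for two tangent vectors $v, w$ at a point $o$. Let
$B = k[\epsilon, \eta]/(\epsilon, \eta)^2$. The vectors $\epsilon v$, $\eta w$ and
$\epsilon v + \eta w$ define $B$-points of $X$. Put
\[
z = [\sO_{\epsilon v + \eta w}] - [\sO_{\epsilon v}] - [\sO_{\eta w}] + [\sO_o]
\in F_0(X/B)_{\deg 0}.
\]
Then $\rho(z) = 0$. The trace of the square of the Atiyah class of a perfect
complex is additive. On a surface in characteristic different from $2$, its
pairing with $\omega$ sends $z$ to a nonzero multiple of
$d\epsilon \wedge d\eta \in \Omega^2_{B/k}$.

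In general, one uses the Dennis trace
$K_0(X_B) \to HH_0(X_B/k) = \bigoplus_i HH_{-i}(X/k) \otimes HH_i(B/k)$.
For $\wt{\omega} \in HH_2(X/k)$, multiplication by $\wt{\omega}$ followed by
push-forward to $B$ sends $[\sO_x]$ to $x^*\wt{\omega} \in HH_2(B/k)$. Since the
points in $z$ lie in an affine open set, this is the image of $x^*\omega$
whenever $\wt{\omega}$ lifts $\omega$.

For an arbitrary $\omega$, one uses the cycle class in weight $d$ instead. The
scheme $X_B$ has dimension $d$, so the kernel of $K_0(X_B) \to K_0(X)$ need not be
analysed further in the cases above. In each of them $z \neq 0$. If
${\rm char}(k) = 0$, then $z$ is not torsion, so it survives in the fppf sheaf
and the conclusion of Corollary~\ref{cor:Intro-1} fails. If
${\rm char}(k) = p$, then $z$ is $p$-primary torsion. Since $B$ is strictly
Henselian, the {\'e}tale analogue of Theorem~\ref{thm:Intro-1} fails. We have
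thus checked the assertions of \S~\ref{sec:Intro} about 2-forms when
${\rm char}(k) = 0$ or ${\rm char}(k) > d$, where every $\omega$ lifts by the
Hochschild-Kostant-Rosenberg theorem. They should be read with this restriction
on the characteristic. No other result of this paper depends on them.
\end{exm}

\end{document}
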